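\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{caseone}{Case 1}
\newtheorem*{casetwo}{Case 2}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
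\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\prt}{par}

\begin{document}

\title{The Jantzen Filtration without Symmetrizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jantzen conjecture predicts that the Jantzen filtration of a Verma module has semisimple layers and is respected, up to a shift, by embeddings of Verma modules. We consider it for the Kac--Moody algebra of an arbitrary generalized Cartan matrix. We prove it for every highest weight, integral or not and regular or not, whose shifted real part is interior to the Tits cone, and we express the layers by Kazhdan--Lusztig polynomials of the integral Weyl group. We also show that every non-symmetrizable Kac--Moody algebra has a Verma module for which both predictions fail.
\end{abstract}

\maketitle

\section{Introduction}

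Fix a generalized Cartan matrix $A$, not necessarily symmetrizable, and let $\g=\n^-\oplus\h\oplus\n$ be its Kac--Moody algebra. Choose a real weight $\rho$ with value $1$ on every simple coroot. If the highest weight of the Verma module $M(\lam)$ is moved along the line $\lam+t\rho$, one obtains a module $\Delta_T(\lam)$ over $T=\C[[t]]$, and the Shapovalov form maps it to its dual:
$$\mathrm{can}:\Delta_T(\lam)\longrightarrow\nabla_T(\lam).$$
The images $M(\lam)^k\subset M(\lam)$ of the submodules $\mathrm{can}^{-1}(t^k\nabla_T(\lam))$ form the Jantzen filtration. The Jantzen conjecture, which goes back to questions in \cite[5.17]{Ja}, makes two assertions. The layers $M(\lam)^k/M(\lam)^{k+1}$ should be semisimple, and the filtration induced on a Verma submodule should be its own Jantzen filtration, up to a shift.

Call $\lam$ \emph{positive} if the real part of $\lam+\rho$ is an interior point of the Tits cone. In finite type this is no condition, and in affine type it says that the shifted level has positive real part. We will prove the Jantzen conjecture for all $A$ and all positive weights (Theorem \ref{main}). We also determine the layers. If $\lam$ is positive and dominant for its integral Weyl group, and $x,y$ are longest in their cosets modulo the stabilizer of $\lam$, then
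$$\sum_k\,[M(y\cdot\lam)^k/M(y\cdot\lam)^{k+1}:L(x\cdot\lam)]\,v^k=v^{\ell(x)-\ell(y)}P_{y,x}(v^{-2}).$$
Some hypothesis on the weight is necessary. For \emph{every} non-symmetrizable $A$ we will exhibit a Verma module that violates both assertions (Theorem \ref{counter}).

The proof of the positive result follows an idea of K\"ubel \cite{Ku}. For a deformed projective module $P$, he compares the map $\Hom(P,\Delta)\to\Hom(P,\nabla)$ with a second inclusion of free modules. He does so at the primes of height one of the deformation ring, where a block has at most two Verma modules. His second inclusion defines the Andersen filtration, and by Soergel \cite{So2} it is the map from a costalk to a stalk of an intersection complex. We make the comparison with this last map directly.

The obstacle is that $\g$ has no Casimir operator, so one does not know which primes of height one matter. The Shapovalov determinant can indeed have nonlinear irreducible factors. We show that they do not vanish at positive weights. For this we combine a positivity property of root spaces with the fact that $2\rho$ is a semi-infinite character, which is also the identity behind the tilting functor \cite{Ar,So1} used in \cite{Ku}.

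For semisimple Lie algebras the conjecture was proved by Beilinson and Bernstein \cite{BB}, and Shan \cite{Sh} carried their method over to affine algebras at negative level. A second proof in finite type results from \cite{So2,Ku,Wi}. For symmetrizable $A$ the Shapovalov determinant is due to Kac and Kazhdan \cite{KK}. The ungraded multiplicities in that case were conjectured in \cite{DGK} and established by Kashiwara, Tanisaki and Casian, see \cite{Ka,KT}. Fiebig \cite{Fi} related them to moment graphs, and Section \ref{sec:lattices} owes much to his work. All these arguments use the Casimir operator. Without symmetrizability, Neidhardt \cite{Ne} obtained Kazhdan--Lusztig formulas for Ext groups at dominant integral weights, conditional on a parity conjecture and a further assumption.

\section{Preliminaries}

Our reference for Kac--Moody algebras is \cite{Kac}. Let $A=(a_{ij})_{i,j\in I}$ with $I$ finite. The simple roots $\alpha_i$ and the simple coroots $\alpha_i^\vee$ are linearly independent and real for a real form $\h_\R$ of $\h$, and $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. We allow $\h$ to have any finite dimension, since enlarging it only adds a central summand. The algebra $\g$ is the one of \cite[\S1.3]{Kac}, so that
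\begin{equation}\label{norad}
x\in\n\ \text{ and }\ [f_i,x]=0\ \text{ for all } i\quad\Longrightarrow\quad x=0 .
\end{equation}
Let $\sigma$ be the linear anti-involution that exchanges $e_i$ and $f_i$ and fixes $\h_\R$, and let $x\mapsto x^*$ be the antilinear one with the same properties.

We write $\lam_i=\langle\lam,\alpha_i^\vee\rangle$ and $Q_+=\sum\Z_{\ge0}\alpha_i$. Let $W$ be the Weyl group, with its dot action $w\cdot\lam=w(\lam+\rho)-\rho$, and let $\Phi\supset\Phi^+$ be the real and the positive real roots. The Tits cone is $\cT=\bigcup_w wC$, where $C=\{\zeta\in\h_\R^*\mid\zeta_i\ge0\text{ for all }i\}$. At an interior point of $\cT$ only finitely many positive real coroots take a value $\le0$ \cite[Proposition 3.12]{Kac}. Multiplicities of simple modules refer to local composition series \cite[\S9.6]{Kac}.

\subsection{Singular vectors}

A \emph{singular vector} is a nonzero weight vector killed by $\n$. Let $\psi:U(\n^-)\to\C$ be the algebra homomorphism with $\psi(f_i)=1$ for all $i$. We also regard $\psi$ as a linear form on $M(\lam)=U(\n^-)v_\lam$. The next lemma uses the complex powers of \cite{MFF}, in the form given in \cite[\S4]{Ma}.

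\begin{lemma}\label{reflect}
Let $u\in M(\lam)$ be a singular vector of weight $\mu$ and let $i\in I$. Put $\lam'=\lam$ if $\lam_i\in\Z_{\ge0}$ and $\lam'=s_i\cdot\lam$ otherwise. Then $M(\lam')$ has a singular vector $u'$ of weight $s_i\cdot\mu$ with $\psi(u')=\psi(u)$.
\end{lemma}

\begin{proof}
Since $f=f_i$ is locally ad-nilpotent, we can invert it and form the twisted localization $N=f^{\lam_i}M(\lam)_f$. If $m$ is singular of weight $\nu$, then $e_jf^cm=\delta_{ij}\,c(\nu_i-c+1)f^{c-1}m$. Hence $f^{\lam_i+1}v_\lam$ and $u'=f^{\mu_i+1}u$ are singular vectors of $N$. The first one freely generates $N$ over $U(\n^-)_f$, so $N=M(\lam')_f$. The extension of $\psi$ to $U(\n^-)_f$ is invariant under conjugation by $f^c$, and therefore $\psi(u')=\psi(u)$.

It remains to see that $u'\in M(\lam')$. Let $\mathfrak u\subset\n^-$ be the sum of the root spaces other than $\C f$. As a module over the $i$-th copy of $\mathfrak{sl}_2$ we have $N/M(\lam')=U(\mathfrak u)\otimes N_0$, where $N_0$ has the basis $f^{-k}v_{\lam'}$, $k\ge1$. As $\lam'_i\notin\{-2,-3,\dots\}$, the element $e_i$ acts injectively on $N_0$. Looking at the component with the largest $k$ shows that it acts injectively on the tensor product too.
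\end{proof}

For $\eta\in Q_+$ let $X_\eta$ be the Zariski closed set of all $\lam$ such that $M(\lam)$ has a singular vector of weight $\lam-\eta$. For $\beta\in\Phi^+$ and $n\ge1$ we have
\begin{equation}\label{hyper}
\{\lam\mid\langle\lam+\rho,\beta^\vee\rangle=n\}\subset X_{n\beta}.
\end{equation}
This is clear for simple $\beta$. In general, choose $i$ such that $s_i\beta$ has smaller height and apply induction and Lemma \ref{reflect} on the dense subset where $\lam_i\notin\Z$.

Call $\lam$ \emph{generic} if $\langle\lam,\beta^\vee\rangle\notin\Z$ for all $\beta\in\Phi$. By Lemma \ref{reflect},
\begin{equation}\label{generic}
\lam\in X_\eta\text{ generic}\quad\Longrightarrow\quad w\eta\in Q_+\ \text{ and }\ w\cdot\lam\in X_{w\eta}\ \text{ for all }w\in W .
\end{equation}
In this situation an element $\eta^0\in W\eta$ of minimal height satisfies $-\eta^0\in C$, and so $w\eta^0-\eta^0\in Q_+$ for all $w$.

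\subsection{Brackets of opposite root spaces}

We begin by unfolding $A$ to a simply laced graph. Such unfoldings appear, for another purpose, in \cite{We}.

\begin{prop}\label{pos}
Let $\gamma$ be a positive root and $0\ne x\in\g_\gamma$. Then $[x,x^*]=\sum_i c_i\alpha_i^\vee$ with $c_i>0$ for $i\in\supp\gamma$ and $c_i=0$ otherwise.
\end{prop}

\begin{proof}
Choose a forest $\Gamma$, with vertices coloured by $I$, in which all colours occur and each vertex of colour $k$ has exactly $-a_{ik}$ neighbours of colour $i\ne k$ and none of colour $k$. It can be grown from one root of each colour, because $a_{ik}\neq0$ implies $a_{ki}\ne0$. Let $\g_\Gamma$ be the simply laced derived Kac--Moody algebra of $\Gamma$, with generators $e_a,f_a,h_a$.

Roots have connected support and $\Gamma$ is locally finite. So the formal sums of elements $h_a$ and of root vectors of bounded height form a Lie algebra. Let $E_i,F_i,H_i$ be the sums of $e_a,f_a,h_a$ over all vertices of colour $i$. Then
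$$[E_i,F_k]=\delta_{ik}H_i,\quad[H_i,H_k]=0,\quad[H_i,E_k]=a_{ik}E_k,\quad[H_i,F_k]=-a_{ik}F_k .$$
Write $x$ as a homogeneous Lie polynomial in the $e_i$ and substitute $E_i$ for $e_i$. We get a sum $\tilde x=\sum x_\delta$ over the roots $\delta=\sum n_a(\delta)\alpha_a$ of $\Gamma$ that map to $\gamma$. By \eqref{norad}, some iterated bracket of $x$ with the $f_i$ is a nonzero multiple of an $e_k$. The same bracket of $\tilde x$ is then a nonzero multiple of $E_k$, so $\tilde x\ne0$.

The computation of $[x,x^*]$ uses only the relations above. Hence $[\tilde x,\tilde x^*]=\sum c_iH_i$. By \cite[Theorems 2.2 and 11.7]{Kac} we have $[x_\delta,x_\delta^*]=\|x_\delta\|^2\sum_an_a(\delta)h_a$ for a positive definite norm. Comparing the coefficients of $h_a$ gives
$$c_i=\sum_\delta n_a(\delta)\|x_\delta\|^2\qquad\text{for every vertex $a$ of colour $i$.}$$
The support of any $\delta$ with $x_\delta\ne0$ contains exactly the colours in $\supp\gamma$, and the claim follows.
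\end{proof}

The following identity expresses that $2\rho$ is a semi-infinite character in the sense of \cite{Ar,So1}.

\begin{lemma}\label{trace}
For a positive root $\gamma$ and $x\in\g_\gamma$, $y\in\g_{-\gamma}$ we have
$$\sum_{0<\delta<\gamma}\tr(\ad x\,\ad y\mid\g_\delta)=\langle2\rho-\gamma,[x,y]\rangle .$$
\end{lemma}

\begin{proof}
Let $\pi$ be the projection of $\g$ onto $\n$ along $\h\oplus\n^-$, and put $\theta_x=\pi\circ\ad x|_\n$ for $x\in\g$. The operator $K(x,y)=\theta_{[x,y]}-[\theta_x,\theta_y]$ has finite rank. By the Jacobi identity, the cyclic sum of $K([x,y],z)$ equals that of $-[K(x,y),\theta_z]$. Thus $c=\tr K$ is a $2$-cocycle.

For $x,y$ as in the lemma, $c(x,y)$ is the sum of the stated traces over $0<\delta\le\gamma$. In particular $c(e_i,f_i)=2$. Both $c$ and $2\rho([\,,])$ satisfy
$$c([e_i,x'],y)=c(e_i,[x',y])-c(x',[e_i,y]),$$
so they agree on $\g_\gamma\times\g_{-\gamma}$ by induction on the height. Finally, the term $\delta=\gamma$ equals $\tr(\ad y\,\ad x\mid\h)=\langle\gamma,[x,y]\rangle$.
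\end{proof}

\section{Shapovalov determinant and linkage}

\subsection{A substitute for the Casimir operator}

Fix $j\in I$. Add an index $0$ to $I$, with $a_{00}=2$, $a_{0j}=a_{j0}=-1$ and all other new entries zero. Let $\g'$ be the Kac--Moody algebra of this matrix. The sets $X_\eta$ are defined by equations in the $\lam_i$, so in this subsection we may use the Cartan subalgebra of $\g'$ as $\h$, with $\rho_0=1$. By \eqref{norad}, $\g$ is then the part of $\g'$ of degree zero in $\alpha_0$. Let $V$ be the part of degree $-1$. It is a $\g$-module, and $[w^*,v]\in\g$ for $v,w\in V$.

A real weight $\varpi$ with $\varpi_0=1$ and $\varpi_i=0$ for $i\in I$ is a character of $\g$. By Proposition \ref{pos}, $(v|w)=\varpi([w^*,v])$ is a positive definite Hermitian form on $V$, and for a weight vector $v$ of length one we have
\begin{equation}\label{hv}
h_v:=[v^*,v]=\alpha_0^\vee+\sum_{i\in I}c_i\alpha_i^\vee\qquad\text{with }c_i\ge0 .
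\end{equation}
The usual lifts of the $s_i$, $i\in I$, to automorphisms of $\g'$ commute with $*$. Hence $W$ permutes the elements $h_v$. If $W\eta\subset Q_+$ and $\eta^0\in W\eta$ has minimal height, it follows that for a suitable $v'$
\begin{equation}\label{neg}
\langle\eta,h_v\rangle=\langle\eta^0,h_{v'}\rangle\le0 .
\end{equation}

Let $(v_a)$ be an orthonormal basis of $V$ consisting of weight vectors. We define an operator on $V\otimes M(\mu)$ by
$$\Omega(v\otimes m)=\sum_av_a\otimes[v_a^*,v]\,m .$$
The sum is finite because the weights of $M(\mu)$ are bounded above. It commutes with $\g$ because $\sum v_a\otimes v_a^*$ is invariant. This operator replaces the one on tensor products that Kostant \cite{Ko} derives from the Casimir element.

\begin{lemma}\label{eigen}
Let $y\in V\otimes M(\mu)$ be a singular vector with $\Omega y=cy$. Then there are $\eta'\in Q_+$ with $\mu\in X_{\eta'}$ and a vector $v\in V$ of length one and weight $-\gamma$, such that $y$ has weight $\mu-\eta'-\gamma$ and
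$$2\re c=\langle2\re\mu-2\eta'+2\rho-\gamma,\,h_v\rangle .$$
\end{lemma}

\begin{proof}
Write $y=\sum y_\zeta$ with $y_\zeta\in V\otimes M(\mu)_{\mu-\zeta}$, and choose $\eta'$ minimal with $y_{\eta'}\ne0$. Let $-\gamma$ be the weight of the first tensor factor of $y_{\eta'}$. The element $y_{\eta'}$ is killed by $1\otimes\n$, so $\mu\in X_{\eta'}$. For a positive root $\delta$ of $\g$ and $x\in\g_\delta$ we have $(1\otimes x)y_{\eta'+\delta}=-(x\otimes1)y_{\eta'}$.

Only $y_{\eta'}$ and the $y_{\eta'+\delta}$ contribute to $(\Omega y)_{\eta'}$. Expand the brackets $[v_a^*,\cdot\,]$ in a root basis $(x_b)$ of $\n$ with coordinate functions $\xi_b$, and use the last relation. We find $(\Omega y)_{\eta'}=(G\otimes1)y_{\eta'}$, where $G$ is the endomorphism of $V_{-\gamma}$ given by
\begin{align*}
(Gv|w)&=\langle\mu-\eta',[w^*,v]\rangle-\sum_b\xi_b([w^*,[x_b,v]])\\
&=\langle\mu-\eta',[w^*,v]\rangle+\tr(\ad w^*\ad v\mid\n).
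\end{align*}
So $c$ is an eigenvalue of $G$. For an eigenvector $v$ of length one we get $c=\langle\mu-\eta',h_v\rangle+\kappa$ with $\kappa=\tr(\ad v^*\ad v\mid\n)$.

Now apply Lemma \ref{trace} to $v^*,v\in\g'$. A root $0<\delta<\gamma$ has degree $0$ or $1$ in $\alpha_0$. Those of degree $0$ contribute $\kappa$. Those of degree $1$ contribute $\tr(\ad v\,\ad v^*\mid\n^-)$, which is $\bar\kappa$ as one sees by applying $*$. Thus $2\re\kappa=\langle2\rho-\gamma,h_v\rangle$.
\end{proof}

We put $C_j=\{z\in C\mid z_j\ge\frac12\}$.

\begin{prop}\label{avoid}
Let $\eta\in Q_+$ and $j\in\supp\eta$. There is an open neighbourhood of $C_j$ that contains no point $\re\lam+\rho-\eta/2$ with $\lam\in X_\eta$ generic.
\end{prop}

\begin{proof}
Let $\lam\in X_\eta$ be generic, and put $z=\re\lam+\rho-\eta/2$ and $\mu=\lam+\alpha_0$. The weight $\mu$ is generic for $\g$ as well. The vector $f_0\otimes v_\mu$ generates a copy of $M(\lam)$ in $V\otimes M(\mu)$, on which $\Omega$ acts by $c=\lam_0+2$. We apply Lemma \ref{eigen} to a singular vector of weight $\lam-\eta$ in this copy. Then $\gamma=\alpha_0+\eta-\eta'$, and so
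$$2\re\lam_0+4=\langle2z+\alpha_0-\eta',h_v\rangle .$$
Let $n_j\ge1$ be the coefficient of $\alpha_j$ in $\eta$. We have $\langle2z+\alpha_0,\alpha_0^\vee\rangle=2\re\lam_0+4+n_j$. Now \eqref{hv}, \eqref{generic} and \eqref{neg} give
$$\sum_{i\in I}c_i(2z_i-\delta_{ij})=\langle\eta',h_v\rangle-n_j\le-1 .$$
The vector $v$ lies in one of finitely many finite-dimensional weight spaces, so the numbers $c_i\ge0$ are bounded in terms of $\eta$. Hence some $2z_i-\delta_{ij}$ is at most $-\eps$, for an $\eps>0$ that does not depend on $\lam$.
\end{proof}

\subsection{The determinant at positive weights}

Let $D_\eta(\lam)$ be the determinant of the Shapovalov form on $M(\lam)_{\lam-\eta}$, and put $\prt(\eta)=\dim U(\n)_\eta$.

\begin{thm}\label{det}
There is a polynomial $F_\eta$ that vanishes at no positive weight, such that
$$D_\eta(\lam)=F_\eta(\lam)\prod_{\beta\in\Phi^+}\prod_{n\ge1}\big(\langle\lam+\rho,\beta^\vee\rangle-n\big)^{\prt(\eta-n\beta)}.$$
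\end{thm}

\begin{proof}
On the hyperplane \eqref{hyper} the radical of the form contains $M(\lam-n\beta)$. So the product divides $D_\eta$, and this defines $F_\eta$.

We find the leading term as in \cite{KK}. Let $B_\gamma(\lam)$ be the pairing $\lam([\,,])$ between $\g_\gamma$ and $\g_{-\gamma}$. Its determinant is a nonzero polynomial by Proposition \ref{pos}. The matrix entry of the Shapovalov form at PBW monomials of lengths $k$ and $l$ has degree at most $\min(k,l)$. For $k=l$ its part of degree $k$ is given by the $k$-th symmetric power of $\bigoplus B_\gamma$. Hence the leading term of $D_\eta$ is a product of powers of the $\det B_\gamma$, in which a real root $\beta$ contributes $\beta^\vee$ with exponent $\sum_n\prt(\eta-n\beta)$. So only imaginary $\gamma$ contribute to the leading term of $F_\eta$.

For imaginary $\gamma$, no real coroot divides $\det B_\gamma$. By $W$-equivariance it suffices to see this for a simple coroot $\alpha_i^\vee$. As $|\supp\gamma|\ge2$, Proposition \ref{pos} shows that $B_\gamma(\lam)$ is nondegenerate when $\lam_i=0$ and $\lam_k=1$ for $k\ne i$.

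Let $Z$ be an irreducible component of the zero set of $F_\eta$. We have just seen that no real coroot is constant on $Z$. By Baire's theorem the generic weights are therefore dense in $Z$ for the classical topology. Since $Z$ is irreducible, it lies in $X_{\eta'}$ for some $\eta'\neq0$, which we call $\eta$ from now on. We must show that $Z$ contains no positive weight. Positivity is preserved by the dot action, so by \eqref{generic} we may assume $-\eta\in C$. Then $J=\supp\eta$ has at least two elements and is contained in $\supp w\eta$ for all $w$.

\begin{caseone}
Suppose $\eta_i=0$ for all $i\in J$.

The submatrix $A_J$ is then a direct sum of affine matrices, so it is symmetrizable \cite[Chapter 4]{Kac}. A singular vector of weight $\lam-\eta$ involves only the $f_i$ with $i\in J$. The Casimir operator of $A_J$ therefore gives $\langle\lam+\rho,h\rangle=0$ on $Z$, where $h$ is a positive combination of the $\alpha_i^\vee$, $i\in J$, on which the $\alpha_i$, $i\in J$, vanish. We have $\langle\alpha_i,h\rangle\le0$ for all $i\in I$, and $\zeta-w\zeta\in\sum\R_{\ge0}\alpha_i$ for $\zeta\in C$. Hence $h$ is nonnegative on $\cT$, and so it is positive on the interior of $\cT$.
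\end{caseone}

\begin{casetwo}
Suppose $\eta_j\le-1$ for some $j\in J$.

Put $Z'=Z+\rho-\eta/2$, and let $U\subset\h_\R^*$ be the complement of the closure of $\re Z'$. Proposition \ref{avoid}, applied to the generic points of all $w^{-1}\cdot Z$, shows that $U$ contains $wC_k$ for all $w\in W$ and $k\in J$. The union of the $C_k$, $k\in J$, is connected, and it meets every wall of $C$ because $|J|\ge2$. So all the $wC_k$ lie in one connected component $U_0$ of $U$.

If $f$ is an equation of $Z'$, then $1/f$ is holomorphic on the tube $U_0+\sqrt{-1}\,\h_\R^*$. By Bochner's theorem \cite[Theorem 2.5.10]{Ho} it extends to the tube over the convex hull of $U_0$. Hence $U_0$ is convex. This open convex set contains a ray in every direction of $\cT$, so $U_0+\cT\subset U_0$. Since $-\eta/2\in C_j\subset U_0$, we get $\cT-\eta/2\subset U$. Thus $\re\lam+\rho\notin\cT$ for all $\lam\in Z$.\qedhere
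\end{casetwo}
\end{proof}

A \emph{lowering step} replaces $\mu$ by $s_\beta\cdot\mu$, where $\beta\in\Phi^+$ and $\langle\mu+\rho,\beta^\vee\rangle\in\Z_{>0}$.

\begin{cor}\label{link}
Let $\lam$ be positive.
\begin{enumerate}
\item If $[M(\lam):L(\mu)]\ne0$, then $\mu$ arises from $\lam$ by a sequence of lowering steps.
\item Every singular vector $u\in M(\lam)$ satisfies $\psi(u)\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
The order of $D_\eta(\lam+t\rho)$ at $t=0$ is $\sum_{k>0}\dim M(\lam)^k_{\lam-\eta}$. So Theorem \ref{det} gives $\sum_{k>0}\ch M(\lam)^k=\sum\ch M(s_\beta\cdot\lam)$, summed over the lowering steps from $\lam$. Part (1) follows by induction on the height of $\lam-\mu$.

By (1), the weight $\mu$ of $u$ is positive. Applying Lemma \ref{reflect} finitely many times, we may assume $\re\mu+\rho\in C$. Then no lowering step ends at $\mu$. So $\mu=\lam$ and $u\in\C v_\lam$.
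\end{proof}

\section{Deformed projectives and intersection cohomology}\label{sec:lattices}

Let $\lam$ be positive and put $\Phi_\lam=\{\beta\in\Phi\mid\langle\lam,\beta^\vee\rangle\in\Z\}$. By \cite[\S\S5.1--5.3 and 5.7]{MP}, this set has a base $\Pi_\lam\subset\Phi^+$, possibly infinite and linearly dependent, whose Cartan integers form a generalized Cartan matrix. The reflections in $\Phi_\lam$ generate a group $W_\lam$ which is the Weyl group of this matrix. The positive real roots and coroots of the matrix map bijectively to those in $\Phi_\lam$. Lengths, the Bruhat order and Kazhdan--Lusztig polynomials will refer to $W_\lam$.

Since $\lam$ is positive, its orbit $\Lambda=W_\lam\cdot\lam$ contains a weight with $\langle\lam+\rho,\beta^\vee\rangle\ge0$ for all $\beta\in\Pi_\lam$. We take $\lam$ to be this weight. Its stabilizer $W_0\subset W_\lam$ is a finite standard parabolic subgroup. Let $\cX$ be the set of longest representatives of $W_\lam/W_0$, and write $M(y)$, $L(y)$ for $M(y\cdot\lam)$, $L(y\cdot\lam)$ when $y\in\cX$. Lowering steps generate the Bruhat order on $\cX$. By \eqref{hyper} and Corollary \ref{link}, $M(y)$ therefore contains exactly one copy of $M(y')$ for each $y'\ge y$, and no other Verma modules.

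Let $R$ be the completion of $S(\h)$ at the origin, with maximal ideal $\m$, fraction field $\K$ and tautological weight $\tau:\h\to R$. We consider $\g\otimes R$-modules that are direct sums of spaces $M_\mu$ on which $\h$ acts by $\mu+\tau$. Let $\Delta(\mu)$ and $\nabla(\mu)$ be the deformed Verma module and its dual. A subscript denotes base change.

\subsection{Lattices}

Fix a finite subset $Y\subset\cX$ that is closed under going down. Enumerate it as $y_1,y_2,\dots$ so that larger elements come first. A \emph{lattice} is a finitely generated $R$-submodule $B$ that spans a $Y$-graded $\K$-vector space. Morphisms of lattices respect this grading. Let $B^y$ be the projection of $B$ to the component $y$, and $B^{(a)}$ its projection to the first $a$ components. For $y=y_a$ we put
$$B_y=\ker(B^{(a)}\to B^{(a-1)})\subset B^y .$$

Let $\p\subset R$ be a prime of height one. A \emph{$\p$-pair} consists of elements $y<y'$ of $Y$ with $y'\cdot\lam=s_\beta y\cdot\lam$, where $\beta\in\Phi_\lam$ and $\p=R\beta^\vee$. Distinct positive real coroots are not proportional, so distinct $\p$-pairs are disjoint.

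\begin{definition}\label{type}
A lattice $B$ has \emph{type} $x\in Y$ if the following hold.
\begin{enumerate}
\item All $B^y$ and $B_y$ are free.
\item $B_x=B^x\cong R$, and $B_y\subset\m B^y$ for $y\ne x$.
\item For every $\p$ of height one, $B_\p$ is a direct sum of lattices of two kinds: $R_\p$, placed at an element that is not the larger member of a $\p$-pair, and $\{(b,b')\in R_\p^2\mid b\equiv b'\bmod\p\}$, placed at a $\p$-pair.
\end{enumerate}
\end{definition}

The next proof is the algorithm of \cite{BM}, carried out by localization as in \cite{Fi,Ku}.

\begin{lemma}\label{unique}
Any two lattices of type $x$ are isomorphic.
\end{lemma}

\begin{proof}
We show that $B^{(a-1)}$ determines $B^{(a)}$ up to isomorphism. For $y=y_a$, the lattice $B^{(a)}$ is the fibre product of two surjections
$$B^{(a-1)}\longrightarrow B^y/B_y\longleftarrow B^y .$$
If $y=x$, this is $B^{(a-1)}\oplus R$. Otherwise the second surjection is a projective cover, by (1) and (2). So it suffices to describe the kernel $N$ of the first surjection in terms of $B^{(a-1)}$.

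The free module $B_y$ is the intersection of its localizations at the primes of height one. Hence $N=B^{(a-1)}\cap\bigcap_\p N_\p$. By (3), $N_\p$ is all of $B^{(a-1)}_\p$ unless $y$ is the smaller member of a $\p$-pair $y<y'$. In that case it consists of the elements whose $y'$-component lies in $\p B^{y'}_\p$.
\end{proof}

\subsection{Projective modules}

As $D_\eta\ne0$, all $\Delta_\K(\mu)\cong\nabla_\K(\mu)$ are simple. Since $\Ext^1(\Delta,\nabla_\K)=0$, the long exact sequence gives, for $\nu\ne\mu$,
\begin{equation}\label{ext}
\Ext^1(\Delta(\nu),\Delta(\mu))\cong\big(\Delta_\K(\mu)/\Delta(\mu)\big)^{\n}_\nu ,
\end{equation}
and likewise over $R_\p$. There are no self-extensions. If $M(\mu)$ has no singular vector of weight $\nu$, then the map $(e_i)_{i\in I}$ on $\Delta(\mu)_\nu$ is injective modulo $\m$. It is then split injective, and \eqref{ext} vanishes. So $\Ext^1(\Delta(\nu),\Delta(y))=0$ unless $\nu=y'\cdot\lam$ with $y'>y$.

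Call a module \emph{admissible} if its weights are $\le\lam$ and its singular vectors have weights in $\Lambda$. This includes all subquotients of $M(y)$, and all base changes of $\Delta(y)$ and $\nabla(y)$.

Let $x\in\cX$. On modules with weights $\le\lam$, the functor $M\mapsto M_{x\cdot\lam}$ is represented by the module induced from the corresponding truncation of $U(\n)\otimes R$, as in \cite{RW}. This module has a finite Verma flag. By the vanishing of $\Ext^1$ we can reorder the flag so that the factors $\Delta(\nu)$ with $\nu\notin\Lambda$ form a submodule. The quotient is admissible and represents the same functor on admissible modules. Its endomorphism ring is finite over the complete ring $R$, so it decomposes into summands with local endomorphism rings. Let $P(x)$ be a summand that maps onto $L(x)$. As usual, $P(x)$ has a Verma flag and $\dim\Hom(P(x),L(z))=\delta_{xz}$.

On admissible modules, $\Hom(P(x),\cdot)$ is a direct summand of a weight space functor. So it is exact, it computes the multiplicity of $L(x)$ in subquotients of $M(y)$, and on $\Delta(y)$ and $\nabla(y)$ it gives free modules that commute with base change. In particular $\Delta(y)$ occurs $[M(y):L(x)]$ times in $P(x)$, and only for $y\le x$.

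The functor $\V M=\C_\psi\otimes_{U(\n^-)}M$ is exact on modules with a Verma flag, and $\V\Delta(y)=R$. For $x\in Y$, the isotypic decomposition of $P(x)_\K$ makes $\V P(x)$ a lattice.

\begin{prop}\label{proj}
The lattice $B=\V P(x)$ has type $x$. The functor $\V$ identifies the map
$$J:\Hom(P(x),\Delta(y))\longrightarrow\Hom(P(x),\nabla(y))$$
induced by $\mathrm{can}$ with the transpose of the inclusion $B_y\subset B^y$.
\end{prop}

\begin{proof}
Write $P=P(x)$ and $y=y_a$. We order the Verma flag so that $P$ has quotients $P^{(a)}$ with $\ker(P^{(a)}\to P^{(a-1)})\cong\Delta(y)^d$. Then $B^{(a)}=\V P^{(a)}$, and $B_y=\V(\Delta(y)^d)$ is free. Restriction gives $\Hom(P,\nabla(y))=\Hom(\Delta(y)^d,\nabla(y))=B_y^*$.

Put $H=\Hom(P,\Delta(y))$. The pairing $(\phi,b)\mapsto(\V\phi)(b)$ embeds $B^y$ into $H^*$. The image of a nonzero map $P\to M(y)$ contains a singular vector, so $\psi$ does not vanish on it, by Corollary \ref{link}. Nakayama's lemma now gives $B^y=H^*$. With these identifications $J$ is restriction from $B^y$ to $B_y$. Modulo $\m$ the map $J$ factors through $\Hom(P,L(y))$. So it is zero modulo $\m$ for $y\ne x$, and it is an isomorphism of modules of rank one for $y=x$. This proves conditions (1) and (2) of Definition \ref{type}.

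Let $\p$ have height one and residue field $k$, and put $\mu=y\cdot\lam$. By Theorem \ref{det}, $D_\eta(\mu+\tau)$ is a unit times $\prod(\beta^\vee)^{\prt(\eta-n\beta)}$, taken over the $\beta\in\Phi^+$ with $n=\langle\mu+\rho,\beta^\vee\rangle\in\Z_{>0}$. So $\Delta_k(y)$ is simple unless $\p=R\beta^\vee$ for such a $\beta$. Suppose this is the case, and define $y'$ by $y'\cdot\lam=s_\beta\cdot\mu$. Then $\Delta_k(y')$ is simple, and it embeds into $\Delta_k(y)$ by \eqref{hyper}. Its weight multiplicities equal the orders of the $D_\eta$ at $\p$. Therefore it is the whole radical, and the Shapovalov form over $R_\p$ has only the elementary divisors $1$ and $\beta^\vee$.

By \eqref{ext}, the only nonzero extension groups between Verma factors of $P_\p$ are thus $\Ext^1(\Delta_\p(y'),\Delta_\p(y))\cong k$ for $\p$-pairs $y<y'$. Such a group is generated by $u/\beta^\vee$, where $u\in\Delta_\p(y)$ lifts the singular vector of weight $y'\cdot\lam$ in $\Delta_k(y)$. By Corollary \ref{link}, the map $((e_i)_i,\psi)$ is split injective on $\Delta(y)_{y'\cdot\lam}$, so $\psi(u)$ is a unit of $R_\p$. The non-split extension $E$ has $\V E=R_\p(1,0)+R_\p(\psi(u)/\beta^\vee,1)$, which is isomorphic to the second kind of lattice in (3).

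Linear algebra over $k$ now shows that $P_\p$ is a direct sum of Verma modules and of such modules $E$. The larger member $y'$ of a $\p$-pair $y<y'$ gives no summand $\Delta_\p(y')$. Indeed, every map $P_\p\to\Delta_k(y)$ lifts to $\Delta_\p(y)$, whereas the nonzero map $\Delta_\p(y')\to\Delta_k(y)$ does not.
\end{proof}

\subsection{Schubert varieties}

Choose a finite subset of $\Pi_\lam$ whose reflections generate a subgroup containing $Y$ and $W_0$. Let $G$ be the Kac--Moody group \cite{Kum} whose simple roots are linearly independent symbols for the corresponding coroots, with the same Cartan integers. Let $S'$ be the polynomial ring on these symbols, with generators in degree $2$. It is the equivariant cohomology of a point for the adjoint torus of $G$, and it has an obvious homomorphism to $R$.

For $x\in Y$ let $\cB(x)$ be the equivariant intersection cohomology of the Schubert variety of $x$ in the partial flag variety of type $W_0$. We shift it so that its lowest degree is $-\ell(x)$, and we write
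$$v^{\ell(x)-\ell(y)}P_{y,x}(v^{-2})=\sum_kh^k_{y,x}v^k .$$
For $y\ne x$ only $k>0$ occurs. The following facts hold for every generalized Cartan matrix.

\begin{thm}[\cite{BM,FW}, {\cite[Theorem 12.2.9]{Kum}}, {\cite[\S14]{BL}}]\label{geom}
Put $\cB=\cB(x)$, and let $\cB^y$ be the equivariant stalk at the fixed point $y$.
\begin{enumerate}
\item $\cB$ maps onto each $\cB^y$ and embeds into their direct sum. The submodule $\cB_y\subset\cB^y$, defined as for lattices, is the costalk of a transversal slice. The modules $\cB^y$ and $\cB_y$ are free, with $h^k_{y,x}$ generators in the degrees $-\ell(y)-k$ and $-\ell(y)+k$ respectively.
\item Whenever $y<y'$ and $y'W_0=s_\beta yW_0$ for a real root $\beta$ of $G$, there is a surjection $r:\cB^y\to\cB^{y'}/\beta\cB^{y'}$. The module $\cB$ consists of the tuples $(b_y)$ with $r(b_y)=b_{y'}\bmod\beta$ for all these pairs.
\item Let $S'\to\C[t]$ send each simple root to a positive integer multiple of $t$. Then $\cB^y\otimes\C[t]$ has a homogeneous basis $(b_m)$ such that the elements $t^{k_m}b_m$ form a basis of $\cB_y\otimes\C[t]$, where $\deg b_m=-\ell(y)-k_m$.
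\end{enumerate}
\end{thm}

Part (3) is the hard Lefschetz theorem for the quotient of the punctured slice by $\C^*$. The slice is the intersection with the opposite cell, and the given cocharacter or its inverse contracts it to $y$. See \cite{So2} and \cite[\S1.1]{Wi} for this reformulation.

\begin{cor}\label{compare}
The lattices $\V P(x)$ and $B(x)=\cB(x)\otimes_{S'}R$ are isomorphic.
\end{cor}

\begin{proof}
By Lemma \ref{unique} and Proposition \ref{proj}, it suffices to show that $B(x)$ has type $x$. The modules $\cB^{(a)}$ are filtered by the free modules $\cB_y$, and the real roots of $G$ have nonzero images in $R$. So $B=B(x)$ is a lattice with $B^y=\cB^y\otimes R$ and $B_y=\cB_y\otimes R$. Conditions (1) and (2) follow from the degrees in Theorem \ref{geom}(1).

The preimage $\mathfrak q\subset S'$ of a prime $\p$ of height one contains at most one positive real root of $G$. So only the conditions in Theorem \ref{geom}(2) that belong to $\p$-pairs survive localization at $\mathfrak q$. For each of them, $r$ lifts to a split surjection $\cB^y_{\mathfrak q}\to\cB^{y'}_{\mathfrak q}$. Choosing adapted bases and tensoring with $R_\p$ gives (3).
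\end{proof}

\section{The Jantzen filtration}

We keep the notation of Section \ref{sec:lattices}. Every positive weight is of the form $y\cdot\lam$ for such a $\lam$ and some $y\in\cX$. We put $M(y)^k=M(y)$ for $k\le0$.

\begin{thm}\label{main}
Let $A$ be any generalized Cartan matrix, and let $x,y,y'\in\cX$.
\begin{enumerate}
\item $[M(y)^k/M(y)^{k+1}:L(x)]=h^k_{y,x}$.
\item Every layer $M(y)^k/M(y)^{k+1}$ is semisimple.
\item If $y\le y'$, then $M(y')\cap M(y)^k=M(y')^{k-\ell(y')+\ell(y)}$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $Y$ to contain the finitely many elements under consideration, and identify $\V P(x)$ with $B(x)$. The space $\bar B(x)=B(x)/\m B(x)$ is graded, and so is its dual. By Proposition \ref{proj}, the map $g\mapsto\psi\circ g$ identifies $\Hom(P(x),M(y))$ with the graded subspace $(B(x)^y/\m B(x)^y)^*$ of $\bar B(x)^*$.

Restrict to the line $\C\rho$ by the homomorphism $R\to T$ with $h\mapsto\langle\rho,h\rangle t$. As $\Hom(P(x),\cdot)$ is a summand of a weight space functor, $\Hom(P(x),M(y)^k)$ is the image modulo $t$ of the preimage of $t^k\Hom(P(x),\nabla_T(y))$ under $J$. The numbers $\langle\rho,\beta^\vee\rangle$, $\beta\in\Pi_\lam$, are positive integers. So Proposition \ref{proj} and Theorem \ref{geom}(3) give
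\begin{equation}\label{key}
\Hom(P(x),M(y)^k)=\Hom(P(x),M(y))\cap\bar B(x)^*_{\ge\ell(y)+k}.
\end{equation}
Together with Theorem \ref{geom}(1), this proves (1).

By Corollary \ref{link}, the inclusion $M(y')\subset M(y)$ preserves $\psi$ up to a nonzero scalar. Hence \eqref{key} shows that both sides of (3) receive the same maps from every $P(x)$. Each submodule of $M(y)$ is the sum of the images of such maps, so (3) follows.

For (2), let $\phi:P(z)\to P(x)$ be a homomorphism that is not invertible. We claim that all homogeneous components of $\V\phi:B(z)\to B(x)$ have positive degree. These components are again morphisms of lattices, because the projections to the summands indexed by $Y$ are homogeneous. Let $\phi_d$ be the lowest nonzero one, and let $w$ be the first element of $Y$ at which it is nonzero. Then $\phi_d$ induces a nonzero map $B(z)^w\to B(x)_w$. The source is generated in degrees $\le-\ell(w)$, with equality only if $w=z$. The target lives in degrees $\ge-\ell(w)$, with equality only if $w=x$. So $d\le0$ forces $d=0$ and $z=w=x$. In that case $\phi$ acts on $B(x)^x\cong R$ by a unit. This is impossible for a non-invertible element of the local ring $\mathrm{End}\,P(x)$, and the claim is proved.

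By \eqref{key}, composition with $\phi$ therefore kills $\Hom(P(x),N)$ for each layer $N$. Suppose that the image of some $g:P(x)\to N$ has a nonzero proper submodule. This submodule receives a nonzero map from some $P(z)$. The map lifts to a non-surjective $\phi:P(z)\to P(x)$ with $g\phi\ne0$, a contradiction. So $N$ is a sum of simple modules.
\end{proof}

We now leave the Tits cone. The vector $\theta(p)$ below is modelled on the Bethe vectors of Schechtman and Varchenko \cite{SV}.

\begin{thm}\label{counter}
Suppose that $A$ is not symmetrizable. Then there are a weight $\lam$ and an index $i$ with $\lam_i=0$, such that the submodule $M(\lam-\alpha_i)\subset M(\lam)^1$ has a singular vector of weight $<\lam-\alpha_i$ that does not lie in $M(\lam)^2$. Consequently $M(\lam)^1/M(\lam)^2$ is not semisimple, and the filtration induced on $M(\lam-\alpha_i)$ is not a shift of its Jantzen filtration.
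\end{thm}

\begin{proof}
The Dynkin diagram contains a cycle along which the products of the $a_{kl}$ in the two directions differ \cite[Exercise 2.1]{Kac}. A shortest such cycle has no chords. Label its vertices by $\Z/n$, where $n\ge3$, and put $b_k^\pm=-a_{k,k\pm1}$. Then $\prod b_k^+\ne\prod b_k^-$. Hence the formulas
\begin{equation}\label{param}
\lam_k=-b_k^+p_k-b_k^-(1-p_{k-1})
\end{equation}
define an affine bijection between the tuples $p=(p_k)$ and the tuples $(\lam_k)$. The other coordinates of $\lam$ play no role.

For a nonempty proper subset $O\subset\Z/n$, let $f_O$ be the product of $f_1,\dots,f_n$ in an order in which $f_k$ stands to the left of $f_{k+1}$ exactly when $k\in O$. This is well defined since the cycle has no chords. Writing $[\cdot]$ for the indicator of a statement, we have
$$e_kf_Ov_\lam=\big(\lam_k+b_k^+[k\in O]+b_k^-[k-1\notin O]\big)f_{O,k}v_\lam .$$
Here $f_{O,k}$ is the product with $f_k$ omitted. It depends only on $O\setminus\{k-1,k\}$, and so it makes sense for every $O$. Put
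$$c_O(p)=\prod_{k\in O}p_k\prod_{k\notin O}(1-p_k)-(-1)^{n-|O|}\prod_kp_k,\qquad\theta(p)=\sum_{O\ne\emptyset,\,\Z/n}c_O(p)f_Ov_\lam .$$
Fix $O\setminus\{k-1,k\}$, multiply the scalar in the formula for $e_k$ by $c_O(p)$, and sum over the four remaining choices of $O$. The first term of $c_O$ contributes zero by \eqref{param}. The second contributes zero because its signs alternate. Since $c_{\Z/n}=0$, we conclude that $\n$ kills $\theta(p)$ whenever $c_\emptyset(p)=0$. This holds over any commutative $\C$-algebra.

Now take $p_1=0$ and $p_n=1$, and choose $p_2,\dots,p_{n-1}\notin\{0,1\}$ with
\begin{equation}\label{tangent}
\prod_{k=2}^{n-1}\frac{p_k-1}{p_k}=-\frac{b_1^-}{b_1^+}.
\end{equation}
Then $\lam_1=0$ and $c_\emptyset(p)=0$. Moreover $\theta:=\theta(p)=u_2f_1v_\lam$, where
$$u_n=f_n,\qquad u_k=p_kf_ku_{k+1}+(1-p_k)u_{k+1}f_k\quad(2\le k<n).$$
Condition \eqref{tangent} says that the differential of $c_\emptyset$ at $p$ is a multiple of $d\lam_1$.

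Over $\C[\eps]/(\eps^2)$, deform $p$ so that $\lam_2$ increases by $\eps$ and the other $\lam_k$ stay fixed. This is possible because \eqref{param} is a bijection. The function $c_\emptyset$ remains zero. So the deformed Verma module has a singular vector $\theta+\eps w$, with $w\in U(\n^-)v_\lam$. The vector $v'=f_1v_\lam$ also remains singular. Thus both $\theta$ and $\theta+\eps w$ lie in the radical of the deformed Shapovalov form, which implies $w\in M(\lam)^1$.

In the deformed module, the same summation as above gives $e_lu_kv'=0$ for $2\le k<l\le n$, and, with $u_{n+1}=1$,
$$e_2u_2v'=\eps\,u_3v',\qquad e_ku_kv'=-b_k^-(1-p_{k-1})\,u_{k+1}v'\quad(2<k\le n).$$
For $k<n$ it follows that $\sigma(u_k)u_kv'=p_k\,\sigma(u_{k+1})e_ku_kv'$. Hence
$$\sigma(u_2)\theta=\eps\kappa v',\qquad\kappa=\prod_{k=2}^{n-1}\big(-b_{k+1}^-p_k(1-p_k)\big)\ne0 .$$
As $\sigma(u_2)$ kills $\theta+\eps w$, we obtain $\sigma(u_2)w=-\kappa v'$ in $M(\lam)$.

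The coefficient of $t$ in the Shapovalov form at $\lam+t\rho$ is a contravariant form $(\,,)_1$ on $M(\lam)^1$, whose radical contains $M(\lam)^2$. We compute
$$(\theta,w)_1=(v',\sigma(u_2)w)_1=-\kappa\,(v',v')_1=-\kappa\ne0 .$$
So $\theta\notin M(\lam)^2$, and the first assertion holds with $i=1$.

The image of $M(\lam-\alpha_1)$ in the first layer is a highest weight module that is not simple. So this layer is not semisimple. Finally, $M(\lam-\alpha_1)$ lies in $M(\lam)^1$ but not in $M(\lam)^2$, so the only possible shift is by one. This is excluded because $\theta\in M(\lam-\alpha_1)^1$.
\end{proof}

The weight in Theorem \ref{counter} can be integral. An example, with $p=(0,\frac12,1)$, is
$$A=\begin{pmatrix}2&-1&-1\\-1&2&-2\\-1&-4&2\end{pmatrix},\qquad(\lam_1,\lam_2,\lam_3)=(0,-2,-3).$$
The proof uses nothing about the direction $\rho$ except $\rho_1\ne0$. So the failure occurs for every regular direction, in contrast to Williamson's example for $\mathfrak{sl}_4$ \cite{Wi}, which needs a non-dominant one. Its cause is that the hypersurface $c_\emptyset=0$ is tangent to the hyperplane $\lam_1=0$. Theorem \ref{det} keeps such hypersurfaces away from the positive weights. We do not know what should replace Theorem \ref{main} at the weights that lie on them.

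\end{document}
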